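# Lovász–Schrijver Lower Bounds for the Minimum Circuit Size Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the Lovász–Schrijver proof system with squares, $\mathrm{LS}_+$, has no short proof of any superpolynomial circuit lower bound. For every Boolean function $f$ on $n$ bits and every $s\ge \mathrm{poly}(n)$, refuting the standard CNF that claims a size $s$ circuit for $f$ takes $2^{s^{\Omega(1)}}$ lines. The bound is unconditional. It holds for dag-like proofs of any rank with arbitrary real coefficients, even if cutting plane inferences are allowed as well. In particular, $\mathrm{LS}_+$ has no efficient proofs of $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.

Following Austrin and Risse, we hard-wire an explicit unbalanced expander into the unknown circuit and leave only a few constants free. We divide these constants between two players, and show that every large enough rectangle of their inputs carries a signed measure for which a lift-and-project step is sound.

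## 1 Introduction

The minimum circuit size problem asks whether a function $f:\{0,1\}^n\to\{0,1\}$, given by its truth table, has a circuit of size $s$. Razborov [Razb98] expressed this as a CNF formula $\mathrm{Circuit}_s(f)$. A refutation of the formula is a proof of a circuit lower bound. A proof system without short refutations therefore cannot efficiently establish $\mathsf{NP}\not\subseteq\mathsf{P/poly}$, and the algorithms it captures cannot efficiently solve the problem.

The formula is expected to be hard even for very strong systems, but unconditional results have come one system at a time. They cover Resolution [Raz04], small width DNF-Resolution, and Polynomial Calculus [Razb98, Razb15]. The case of Polynomial Calculus Resolution over $\mathbb F_2$ was settled only recently [GGRT26].

Austrin and Risse [AR23] were the first to treat a system that reasons with inequalities. They showed that Sum-of-Squares needs degree $s^{1-\varepsilon}$ for every $f$, and exponential size for a class of functions. Related bounds are now known for rank principles in Sherali–Adams [GGRT26] and in Sum-of-Squares [KY26]. Both of these systems are *static*: a proof is a single polynomial identity.

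This paper is about the *dynamic* system of Lovász and Schrijver [LS91, GHP02]. A proof multiplies known linear inequalities by literals, adds squares, and obtains a new linear inequality, which it may then use any number of times. A short proof can have very large rank, so degree bounds say nothing about its length.

Lower bounds for this system have been hard to come by for any formula. The classical ones concern tree-like or static proofs [KI06, BPS07, PS12], or the weaker operator that treats one variable at a time [Das05]. The known route through monotone interpolation leads to monotone linear programming circuits [OP19]. A recent preprint of Sheshadri [She26] announces exponential bounds for dag-like proofs with squares. We do not use it, and we claim no priority for dag-like bounds as such.

For circuit lower bounds, the standard argument combines feasible interpolation, which Pudlák [Pud99] proved for the system without squares, with the existence of strong pseudorandom generators [Razb95]. To our knowledge no unconditional superpolynomial bound on dag-like refutations of $\mathrm{Circuit}_s(f)$ was known, with or without squares.

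### 1.1 Our Results

We prove such a bound for every function.

**Theorem 1.1.** *There are constants $d$ and $\varepsilon>0$ such that the following holds. For all $n\ge2$, all $s\ge n^d$ and all $f:\{0,1\}^n\to\{0,1\}$, every $\mathrm{LS}_+$ refutation of $\mathrm{Circuit}_s(f)$ has more than $2^{s^\varepsilon}$ lines. This remains true if semantic cuts are allowed.*

The formula is the usual one for circuits of fan-in two. We count only linear inequalities, and we put no bound on their coefficients or on the number of premises of a lift-and-project step. Going through all circuits gives a refutation of length $2^{O(s\log s)}$, so only the value of $\varepsilon$ can be improved.

**Corollary 1.2.** *If $s=n^{\omega(1)}$, then for no sequence of functions $f_n$ do the formulas $\mathrm{Circuit}_s(f_n)$ have $\mathrm{LS}_+$ refutations of length quasi-polynomial in the size $2^n$ of the truth table.*

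For the satisfiability function this is the statement about $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.

### 1.2 Overview of Proof Techniques

**The planted circuit.** The idea of [AR23] is to fix all of the circuit except a few constants. Small selector circuits for an explicit expander let each input $\alpha$ choose a parity of these constants, and every evaluation variable becomes a simple function of them. We keep this construction, but we cannot plant a linear system with it, since linear systems have quasi-polynomial Cutting Planes refutations [FGI+21].

Instead we divide the constants between Alice and Bob, in the spirit of [FPPR17, HP17]. On input $\alpha$, Alice's parities point at one of Bob's parities, and she claims that it has the value that makes the output equal to $f(\alpha)$. The resulting problem resembles Andreev's monotone function [AB87].

**Rectangles.** Each line now has the form $a(x)+b(y)\ge0$. As in [GGKS18], we discard a few inputs of each player per line. We then show that no line is false on a whole *structured* rectangle, where a few claims are fixed and true and the others are spread out. The notion of spreadness comes from [GLM+16, LMM+22].

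**Lift-and-project steps.** Most of the work lies here. One multiplication turns the clauses of an *and* gate into an exact quadratic equation, and no probability distribution satisfies all these equations. We use a signed measure, obtained by truncating the indicator that all claims are true, as in pseudo-calibration [BHK+16].

There are two difficulties. First, there are $2^n$ pointers and each has at most $s$ values, the opposite of the regime in the usual lifting theorems. Hypercontractivity lets us bound their joint effect independently of their number. Second, the measure satisfies the equations only approximately, and unbounded coefficients could amplify the error. We show that the terms responsible for the error cannot cancel each other. A small perturbation of the measure then gives the error the sign we need.

### 1.3 Organization

Section 2 collects the background. Section 3 constructs the planted circuit and states the main lemma. Section 4 derives Theorem 1.1 from it, and Section 5 proves it. Section 6 lists some open questions.

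## 2 Preliminaries

Logarithms are in base 2. The density of a subset $X$ of a finite universe is written $\mu(X)$. We write $\mathbb E_X$ for the average over $X$, and $\|g\|^2=\mathbb E\,g^2$. The *oscillation* of a function is its maximum minus its minimum.

We use four known results.

**Theorem 2.1** ([GUV09]). *For $2\le r\le|\mathcal U|$ there is a bipartite graph on $\mathcal U$ and $[m]$, with left degree $D=O((\log|\mathcal U|\log r)^2)$ and $m\le D^2r^2$, in which any $t\le r$ left vertices have at least $3Dt/4$ neighbors. The neighbors of a vertex are computable in time $\mathrm{poly}(\log|\mathcal U|)$.*

For $z\in\mathbb F_2^m$ let $\langle u,z\rangle=\bigoplus_{i\in N(u)}z_i$. Every nonempty set of at most $r$ left vertices has a neighbor adjacent to exactly one of them. Hence for uniform $z$ the bits $\langle u,z\rangle$ are uniform and $r$-wise independent.

**Lemma 2.2** (Bonami, see [O'D14]). *Let $q$ be even and $j\ge1$, and let $\xi_1,\xi_2,\dots$ be $jq$-wise independent uniform signs. If $P=\sum_{|U|=j}d_U\prod_{i\in U}\xi_i$, then $\Pr[P^2>(4q)^j\sum_U d_U^2]\le2^{-q}$.*

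This is Markov's inequality applied to $\|P\|_q\le(q-1)^{j/2}\|P\|_2$. The $q$th moment is the same as under full independence.

**Lemma 2.3** ([BR94]). *Let $q\ge4$ be even, and let $Z$ be a sum of $q$-wise independent $[0,1]$-valued variables with mean $\bar Z$. Then $\Pr[|Z-\bar Z|\ge t]\le8\big((q\bar Z+q^2)/t^2\big)^{q/2}$.*

**Lemma 2.4** (Goemans, see [Rad98]). *Let $c\in\mathbb R^V$ and $z_1,\dots,z_t\in\{-1,0,1\}^V$ satisfy $0<c\cdot z_{i+1}\le\frac12\,c\cdot z_i$ for all $i<t$. Then $t=O(V\log V)$.*

### 2.1 Lovász–Schrijver Proofs

A line is an inequality $\ell\ge0$, where $\ell$ is a real affine function of the variables. A literal is a variable $z$ or its complement $1-z$.

**Definition 2.5.** An $\mathrm{LS}_+$ refutation with semantic cuts is a sequence of lines that ends in $-1\ge0$ and in which every line $\ell\ge0$ is of one of the following kinds.

1. *Axiom.* Either $\ell$ is a literal, or $\ell=z_1+\dots+z_t-1$ for a clause $z_1\vee\dots\vee z_t$ of the formula.
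2. *Lift-and-project.* On all Boolean points
$$\ell=\sum_i c_i\,z_i\,\ell_i+\sum_i h_i^2,\tag{1}$$
where the $c_i$ are nonnegative, the $z_i$ are literals, the $\ell_i\ge0$ are earlier lines, and the $h_i$ are affine.
3. *Semantic cut.* There are two earlier lines such that $\ell\ge0$ holds at every Boolean point satisfying both.

The usual definition [GHP02] also records quadratic lines, but only linear lines may be multiplied. Each linear line of such a proof follows from earlier linear lines by one step (1), so our bound applies to it. Semantic cuts include Chvátal–Gomory rounding.

### 2.2 The Circuit Size Formula

We use Razborov's 4-CNF, as written out in [AR23, Appendix A]. It describes $s$ gates over $\wedge,\vee,\neg$, each with two input wires.

The *structure variables* give the operation of each gate and the source of each wire. A source is an input, an earlier gate, or a constant, and the value of such a constant is itself a structure variable. For each $\alpha\in\{0,1\}^n$, the *evaluation variables* give the values of all wires and gates on input $\alpha$.

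The clauses say that the structure variables describe a circuit. They also say, for each $\alpha$, that each wire carries the value of its source, that each gate applies its operation to its wires, and that the last gate outputs $f(\alpha)$. There are $O(s^2+s2^n)$ variables.

## 3 On Circuits and Rectangles

Let $w\ge n$ be an even integer with $w^C\le s\le w^{2C}$, where $C$ is an absolute constant fixed in Lemma 3.1. We assume throughout that $w$ is sufficiently large. Let $M$ be the power of two with $w^{200}\le M<2w^{200}$, and put
$$k=w^2,\qquad q=w^4,\qquad \lambda=4q,\qquad \rho=w^{-100},\qquad \tau=w^{-41}.$$

Apply Theorem 2.1 with $\mathcal U=\{0,1\}^n\times[M]$ and $r=w^7$. This gives $2m\le w^{20}$. Alice holds $x=(x^1,x^2)\in\mathcal X=\mathbb F_2^{2m}$, and Bob holds $y=(y^1,y^2)\in\mathcal Y=\mathbb F_2^{2m}$.

We call $\alpha\in\{0,1\}^n$ a *row* and $\pi=(\alpha,i)\in\mathcal U$ a *position* in that row. Identifying $[M]$ with $\{0,1\}^{\log M}$, define
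$$P_\alpha(x)=\big(\langle(\alpha,i),x^1\rangle\big)_{i\le\log M},\qquad c_\alpha(x)=\langle(\alpha,1),x^2\rangle\oplus f(\alpha),\qquad v_\pi(y)=\langle\pi,y^1\rangle\oplus\langle\pi,y^2\rangle .$$

We say that $x$ *points at* $(\alpha,i)$ if $P_\alpha(x)=i$. A *claim* is a pair $Q=(\pi,c)$ of a position $\pi=(\alpha,i)$ and a bit. We say that $x$ *makes* $Q$ if $x$ points at $\pi$ and $c_\alpha(x)=c$. Let
$$A_Q=\{x: x\text{ makes }Q\},\qquad B_Q=\{y:v_\pi(y)=c\}.$$
For a set $T$ of claims, $A_T$ and $B_T$ are the corresponding intersections.

The pairs $(P_\alpha,c_\alpha)$ are uniform and $q$-wise independent. The bits $v_\pi$ are $w^7$-wise independent, and so are the bits $c_\alpha$ once $x^1$ is fixed. In particular, at most $q$ claims $T$ in distinct rows satisfy $\mu(A_T)=(2M)^{-|T|}$ and $\mu(B_T)=2^{-|T|}$. There are at most $2^{2w-1}$ claims, and the formula has at most $2^{2w}$ variables.

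**Lemma 3.1.** *If $C$ is large enough, the variables of $\mathrm{Circuit}_s(f)$ can be replaced by Boolean functions of $x$ and $y$ so that the following holds.*

1. *Each variable becomes a function of one of the following:*
   - *(a) two linear forms in $x$;*
   - *(b) the pair $(P_\alpha,c_\alpha)$ for one row $\alpha$;*
   - *(c) two linear forms in $y^1$, or two linear forms in $y^2$;*
   - *(d) the pair $(\langle\pi,y^1\rangle,\langle\pi,y^2\rangle)$ for one position $\pi$.*
2. *For each clause there is a position $\pi$ such that the clause can be false at $(x,y)$ only if $x\in A_Q$ and $y\notin B_Q$ for a claim $Q$ at $\pi$.*

*Proof.* We fix the structure variables to describe the following circuit, leaving $4m$ constants free. These are the bits of $x$ and $y$.

As in [AR23], for each $i\in[M]$ and $t\in[m]$ a selector circuit of size $\mathrm{poly}(w)$ decides from $\alpha$ whether $t\in N(\alpha,i)$. For $z\in\{x^1,x^2,y^1,y^2\}$, we take the *and* of each selector with $z_t$ and add up the results one at a time. This computes $\langle(\alpha,i),z\rangle$. Each $g\oplus h$ is implemented as $(g\vee h)\wedge\neg(g\wedge h)$. For fixed $\alpha$, all these gates are of kind (a) or (c).

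One more *xor* gives $v_{(\alpha,i)}$, using gates of kind (d). A decoder computes the bits $u_i=[P_\alpha=i]$. Finally the circuit computes $t_i=u_i\wedge v_{(\alpha,i)}$ and outputs
$$\langle(\alpha,1),x^2\rangle\oplus\bigvee_i t_i.$$
The size is $\mathrm{poly}(w)$, which determines $C$. We pad with unused gates at the start.

Every evaluation variable that precedes the gates $t_i$ gets its true value. We give $t_i$ the value $u_i\wedge c_\alpha(x)$, and evaluate the later gates from these values. The decoder, the $t_i$ and the later gates are then of kind (b), and the output is $f(\alpha)$. Every wire gets the value of its source.

Only the clauses describing the operation of a gate $t_i$ can fail. They fail only when $u_i=1$ and $v_{(\alpha,i)}(y)\ne c_\alpha(x)$. ∎

From now on we regard each line as a function $\ell(x,y)=a(x)+b(y)$, where $a$ and $b$ are affine in the variables of the formula.

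A distribution $\nu$ on $\mathcal X$ is *$(\eta,t)$-spread* on a set $\Gamma$ of rows if $\nu(A_T)\le\eta^{|T|}$ for every set $T$ of at most $t$ claims in distinct rows of $\Gamma$. A set is spread if its uniform distribution is. For a set $I$ of claims in distinct rows, $\Gamma(I)$ denotes the remaining rows.

**Definition 3.2** (structured). A set $X\subseteq A_I$ is *structured with core $I$* if $|I|\le w$, $\mu(X)\ge2^{-w^3}$, and $X$ is $(2/M,k+1)$-spread on $\Gamma(I)$. The rectangle $X\times Y$ is structured if in addition $Y\subseteq B_I$ and $\mu(Y)\ge2^{-w^3}$.

Earlier lines need not hold at every point of a structured rectangle. We will only know that they hold on average under the following distributions.

**Definition 3.3** (admissible). A product distribution $\nu\times\nu'$ on $\mathcal X\times\mathcal Y$ is *admissible* if there is a set $J$ of at most $w+1$ claims such that

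1. its support lies in $A_J\times B_J$;
2. $\nu$ is $(\rho,2w)$-spread on $\Gamma(J)$; and
3. $\nu'(B_T)\ge4^{-|T|}$ whenever $T$ consists of at most $w$ claims in $\Gamma(J)$, all made by one $x$ in the support of $\nu$.

The lower bound rests on the next lemma.

**Lemma 3.4.** *Let $X_0\times Y_0$ be structured and let $\ell$ satisfy (1). Suppose that every premise $\ell_i$ has nonnegative expectation under every admissible distribution supported in $X_0\times Y_0$. Then $\ell(x,y)\ge0$ for some $(x,y)\in X_0\times Y_0$.*

## 4 The Lower Bound

We start with two facts about spread sets. For a set $U$ of positions, let $\psi_U(y)=\prod_{\pi\in U}(-1)^{v_\pi(y)}$.

**Lemma 4.1.** *Every $E\subseteq\mathcal X$ of density at least $4^{-w}$ has a structured subset.*

*Proof.* Among the sets $I$ of at most $w+k+1$ claims in distinct rows, choose one that maximizes $\mu(E\cap A_I)(M/2)^{|I|}$. The maximum is at least $4^{-w}$ and at most $4^{-|I|}$, so $|I|\le w$. By maximality $E\cap A_I$ is $(2/M,k+1)$-spread on $\Gamma(I)$. Its density is at least $4^{-w}(2/M)^w\ge2^{-w^3}$. ∎

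**Lemma 4.2.** *Let $x$ be random, and let $T(x)$ be a set of at most $2w$ claims made by $x$. Suppose that $\Pr[T\subseteq T(x)]\le(8\rho)^{|T|}$ for all $T$. Then every $y$ outside a set of density $2^{-q/2}$ lies in $B_{T(x)}$ for some $x$ in the support.*

*Proof.* Expand
$$Z(y)=\mathbb E_x\prod_{(\pi,c)\in T(x)}\big(1+(-1)^{c+v_\pi(y)}\big)=1+\sum_{U\ne\emptyset}d_U\psi_U(y).$$
Here $|d_U|$ is at most the probability that all positions of $U$ occur in $T(x)$. Thus for $|U|=j$ each $|d_U|$ is at most $(16\rho)^j$, and their sum is at most $(2w)^j$. Hence $\sum_{|U|=j}d_U^2\le(32w\rho)^j$.

By Lemma 2.2, outside a set of density $2w2^{-q}$, the degree $j$ part of $Z$ has absolute value at most $(32w\rho\lambda)^{j/2}\le4^{-j}$ for every $j$. There $Z(y)>0$, so one of the products is nonzero. ∎

Now consider a refutation $\ell_1,\dots,\ell_S$ with $S\le2^w$, and write $\ell_j=a_j(x)+b_j(y)$. Starting from $\mathcal X_0=\mathcal X$ and $\mathcal Y_0=\mathcal Y$, we define decreasing sets $\mathcal X_j$ and $\mathcal Y_j$.

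**Alice's sets.** Call $I$ a *witness* for $x\in\mathcal X_{j-1}$ if $x\in A_I$ and there is a structured subset of $\mathcal X_{j-1}$ with core $I$ on which $a_j\le a_j(x)$. Let $\mathcal X_j$ consist of the points that have a witness, and fix one witness $I_j(x)$ for each.

The discarded points have density less than $4^{-w}$. Otherwise they would contain a structured set by Lemma 4.1, and the point of that set with the largest $a_j$ would have a witness.

**Bob's sets.** For each set $J$ of at most $2w$ claims and each $y\in\mathcal Y_{j-1}\cap B_J$, let
$$\Lambda_j(J,y)=\{y'\in\mathcal Y_{j-1}\cap B_J:\ b_j(y')\le b_j(y)\}.$$
To obtain $\mathcal Y_j$, discard $y$ if $\mu(\Lambda_j(J,y))<2^{-6w^2}$ for some such $J$.

The points discarded for one $J$ themselves form a set $\Lambda_j(J,y)$ of density less than $2^{-6w^2}$. There are at most $2^{5w^2}$ sets $J$, so the total loss is at most $2^{-w^2}$.

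Call $\ell_j$ *safe* if it is not negative throughout any structured rectangle contained in $\mathcal X_{j-1}\times\mathcal Y_{j-1}$.

**Claim 4.3.** *If $\ell_j$ is safe, then the following statements hold.*

1. *For $x\in\mathcal X_j$, the set $\{y\in\mathcal Y_{j-1}\cap B_{I_j(x)}:\ell_j(x,y)<0\}$ has density less than $2^{-w^3}$.*
2. *If $x\in\mathcal X_j$ and $y\in\mathcal Y_j\cap B_{I_j(x)}$, then $\ell_j(x,y)\ge0$.*
3. *The expectation of $\ell_j$ is nonnegative under every admissible distribution supported in $\mathcal X_j\times\mathcal Y_j$.*

*Proof.* If item 1 failed, the set in question and the structured set behind the witness would form a structured rectangle on which $\ell_j<0$. If item 2 failed, the set in item 1 would contain $\Lambda_j(I_j(x),y)$, which is too large.

For item 3, suppose the expectation under an admissible $\nu\times\nu'$ is negative, and let $J$ be as in Definition 3.3. Then $a_j$ does not stochastically dominate $-b_j$. So there is a $\theta$ such that the subsets $A=\{a_j\le\theta\}$ and $B=\{b_j<-\theta\}$ of the two supports satisfy $\nu(A)+\nu'(B)>1$.

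Both sets are nonempty, and $\ell_j<0$ on $A\times B$. Moreover $B$ meets every set of $\nu'$-measure at least $\nu(A)$.

Among the sets $T$ of at most $2w$ claims in distinct rows of $\Gamma(J)$, choose one that maximizes $\nu(A\cap A_T)(8\rho)^{-|T|}$. Comparing with the empty set and using spreadness gives $\nu(A)\le8^{-|T|}$.

Suppose first that $|T|\ge w$, and take any $x\in A$. Admissibility gives $\nu'(B_{I_j(x)})\ge4^{-w}\ge\nu(A)$. So $B$ meets $B_{I_j(x)}$, contradicting item 2.

Suppose now that $|T|<w$. Then $\nu'(B_T)\ge4^{-|T|}\ge\nu(A)$, so there is a $y\in B\cap B_{J\cup T}$. The set $\Lambda=\Lambda_j(J\cup T,y)$ has density at least $2^{-6w^2}$, and $\ell_j<0$ on $A\times\Lambda$.

Draw $x$ from $\nu$ conditioned on $A\cap A_T$. By the maximality of $T$, Lemma 4.2 applies to the sets $I_j(x)\setminus(J\cup T)$. Hence at least half of $\Lambda$ is covered by the sets $B_{I_j(x)}$ with $x\in A$. There are at most $2^{3w^2}$ different witnesses, so one of them covers a part of $\Lambda$ of density at least $2^{-w^3}$. This contradicts item 1. ∎

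We can now prove the main theorem.

*Proof of Theorem 1.1.* Let $w$ be the largest even integer with $w^C\le s$. If $d$ is large enough, then $w$ meets the assumptions of Section 3, and $w\ge s^\varepsilon$ for $\varepsilon=1/(2C)$. Suppose there is a refutation with $S\le2^w$ lines.

We show by induction that every $\ell_j$ is safe. Let $X\times Y\subseteq\mathcal X_{j-1}\times\mathcal Y_{j-1}$ be structured with core $I$. We must find a point of $X\times Y$ at which $\ell_j\ge0$.

*Axioms.* Literals are nonnegative everywhere. For a clause, let $\pi$ be the position from Lemma 3.1. If the row of $\pi$ occurs in $I$, the clause holds on all of $X\times Y$. Otherwise some $x\in X$ does not point at $\pi$, by spreadness, and the clause holds at every $(x,y)$.

*Semantic cuts.* Let the premises be $\ell_{j'}$ and $\ell_{j''}$. Apply Lemma 4.2 to a uniform $x\in X$ and the sets $(I_{j'}(x)\cup I_{j''}(x))\setminus I$. Since $\mu(Y)>2^{-q/2}$, there is a point $(x,y)\in X\times Y$ with $y\in B_{I_{j'}(x)}\cap B_{I_{j''}(x)}$. By item 2 of Claim 4.3 both premises hold there, and so does $\ell_j\ge0$.

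*Lift-and-project.* Item 3 of Claim 4.3 supplies the hypothesis of Lemma 3.4, which gives the point.

Hence the last line is safe. But $\mu(\mathcal X_{S-1})\ge1/2$, so $\mathcal X_{S-1}$ has a structured subset, with some core $I$. Also
$$\mu(\mathcal Y_{S-1}\cap B_I)\ge2^{-w}-2^{w-w^2}\ge2^{-w^3}.$$
The last line equals $-1$ on the resulting structured rectangle, a contradiction. ∎

## 5 Soundness of Lift-and-Project Steps

This section proves Lemma 3.4. Let $I$ be the core of $X_0\times Y_0$, and put $\Gamma=\Gamma(I)$.

### 5.1 Basic Rectangles and the Kernel

Fixing the two linear forms of a variable of kind (a) or (c) gives a set that we call an *Alice cell* or a *half cell*, respectively. We also count $\mathcal X$ as an Alice cell. Fixing $\langle\pi,y^1\rangle$ and $\langle\pi,y^2\rangle$ gives a *$\pi$-cell*. The *basic rectangles* are:

- (R1) $Z\times\mathcal Y$, for an Alice cell $Z$;
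- (R2) $\mathcal X\times Z$, for a half cell $Z$;
- (R3) $\{x: x\text{ does not point at }\pi\}\times Z$, for a $\pi$-cell $Z$;
- (R4) $A_Q\times Z$, for a claim $Q$ at $\pi$ and a $\pi$-cell $Z$.

A rectangle (R4) is *bad* if $Z$ is disjoint from $B_Q$. All other basic rectangles are *good*. There are $2^{O(w)}$ basic rectangles, and at most $2^{2w}$ are bad. Bad rectangles from the same row are disjoint. Let $\Gamma_R$ be $\Gamma$ without the row of $Q$ in case (R4), and let $\Gamma_R=\Gamma$ otherwise.

By Lemma 3.1, the set on which a literal equals 1 is a disjoint union of basic rectangles. So (1) becomes
$$\ell=\sum_{R\text{ good}}1_RL_R+F+\sum_ih_i^2,\qquad F=\sum_{R\text{ bad}}1_RL_R,\tag{2}$$
where each $L_R=a_R(x)+b_R(y)$ is a nonnegative combination of premises.

Let $\chi_\alpha(x,y)$ be $1$ if the claim that $x$ makes in row $\alpha$ is true of $y$, and $-1$ otherwise. For a set $\Gamma'$ of rows, let $e_j^{\Gamma'}$ be the $j$th elementary symmetric polynomial in $(\chi_\alpha)_{\alpha\in\Gamma'}$. Put $K_j^{\Gamma'}=\sum_{i=0}^je_i^{\Gamma'}$. For $\alpha\in\Gamma'$ we have
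$$K_j^{\Gamma'}=(1+\chi_\alpha)\,K_{j-1}^{\Gamma'\setminus\{\alpha\}}+e_j^{\Gamma'\setminus\{\alpha\}}.\tag{3}$$
Our measure will be a perturbation of $K_k^\Gamma$.

For a set $U$ of positions in distinct rows, let $\varphi_U(x)=\prod_{(\alpha,i)\in U}[P_\alpha(x)=i]\,(-1)^{c_\alpha(x)}$. Then
$$e_j^{\Gamma'}=\sum_U\varphi_U(x)\psi_U(y),$$
where $U$ ranges over the sets of $j$ positions in distinct rows of $\Gamma'$.

**Lemma 5.1.** *Let $X$ and $Y$ have density at least $2^{-q/2}$, and let $X$ be $(\rho,k)$-spread on $\Gamma'$. For all real functions $g$ on $X$ and $h$ on $Y$:*

1. *$\sum_{|U|=j}(\mathbb E_Y h\psi_U)^2\le2\lambda^j\|h\|^2$ for $1\le j\le k+1$, where the sum is over all sets of $j$ positions;*
2. *$\sum_{U}(\mathbb E_X g\varphi_U)^2\le(3\lambda\rho)^j\|g\|^2$ for $1\le j\le k$, where the sum is over the sets of $j$ positions in distinct rows of $\Gamma'$;*
3. *$|\mathbb E_{X\times Y}\,g\,h\,e_j^{\Gamma'}|\le w^{-j}\|g\|\|h\|$ for $1\le j\le k$.*

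*Item 1 also holds for subsets of $\mathbb F_2^m$, with the bits $\langle\pi,\cdot\rangle$ in place of $v_\pi$.*

*Proof.* By duality, items 1 and 2 are bounds on $\mathbb E P^2$ for $P=\sum d_U\psi_U$ and for $P=\sum d_U\varphi_U$, where $\sum d_U^2=1$.

In the first case Lemma 2.2 gives $P^2\le\lambda^j$ outside a $2^{-q/2}$ fraction of $Y$, and $P^2\le2^{2wj}$ always. So $\mathbb E_YP^2\le2\lambda^j$.

In the second case, fix $x^1$. Then $P$ is a polynomial in the signs $(-1)^{c_\alpha}$. Its squared coefficients add up to $\sigma(x)$, the sum of $d_U^2$ over the sets $U$ at all of whose positions $x$ points. Lemma 2.2 gives $P^2\le\lambda^j\sigma(x)$ outside a $2^{-q/2}$ fraction of $X$, and $P^2\le2^{wj}$ always. Spreadness gives $\mathbb E_X\sigma\le(2\rho)^j$. Hence
$$\mathbb E_XP^2\le(2\lambda\rho)^j+2^{wj-q/2}\le(3\lambda\rho)^j.$$

Item 3 follows from items 1 and 2 by Cauchy–Schwarz. ∎

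### 5.2 Pruning the Rectangle

The *marginals* of a function $G$ on a rectangle are $x\mapsto\mathbb E_yG(x,y)$ and $y\mapsto\mathbb E_xG(x,y)$. We need to control them at every point.

**Lemma 5.2.** *There is a nonempty rectangle $X\times Y\subseteq X_0\times Y_0$ such that every basic rectangle $R$ with nonempty intersection $X_R\times Y_R=R\cap(X\times Y)$ has the following properties.*

- *(P1) The sets $X_R$ and $Y_R$ have density at least $2^{-q/2}$, and they contain at least a $2^{-w/2}$ fraction of $X$ and $Y$. The set $X_R$ is $(\rho/2,k)$-spread on $\Gamma_R$.*
- *(P2) For $1\le j\le k$, both marginals of $e_j^{\Gamma_R}$ on $X_R\times Y_R$ have absolute value at most $w^{-j}$ everywhere.*
- *(P3) If some $x\in X_R$ makes a set $T$ of at most $w$ claims in $\Gamma_R$, then at least a $\frac34 2^{-|T|}$ fraction of $Y_R$ lies in $B_T$.*
- *(P4) If $R$ is bad, then $a_R$ on $X_R$ and $b_R$ on $Y_R$ each have variance at least $2^{-8w}$ times their squared oscillation.*

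*Proof.* We use two procedures. Each applies to a set of inputs of either player with density at least $2^{-w^3-2}$.

*Cleaning.* As long as some cell contains a fraction of the current set strictly between $0$ and $\tau$, delete its points. On Alice's side, do the same for the sets $A_Q$ with threshold $\tau/M$.

The indicator of a cell has degree at most two over $\mathbb F_2$. Each deleted cell contains a point outside all earlier ones, so these indicators are linearly independent. Hence at most $w^{40}$ cells are deleted.

Fewer than $16qM$ sets $A_Q$ are deleted. Otherwise consider the moment when that many have been deleted. The fraction lost so far is at most $(w^{40}+16q)\tau<1/2$. For uniform $x\in\mathcal X$, the number of these claims made by $x$ has mean $8q$. By Lemma 2.3 it is zero with probability at most $8\cdot2^{-q}$, which is less than the density of the remaining set.

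Thus cleaning keeps at least half of the points.

*Flattening.* For a bad $R$, consider $a_R$ or $b_R$ on the part of the current set that lies in the corresponding side of $R$. If its oscillation is $\omega$ and its variance is less than $2^{-7w}\omega^2$, delete the points of that part at distance more than $\omega/4$ from the mean. Repeat as long as this is possible for some $R$.

By Chebyshev's inequality, one step deletes at most a $2^{4-7w}$ fraction. It also at least halves the oscillation. An oscillation is the value of a fixed linear form at a difference of two Boolean assignments, so Lemma 2.4 allows at most $2^{3w}$ steps for each $R$. In total at most a $2^{-w}$ fraction is deleted.

**Step 1: Bob's set.** Clean and then flatten $Y_0$ to obtain $Y_1$. Every cell now contains none of $Y_1$ or at least a $\tau/2$ fraction of it. For a set $U$ of $j$ positions, $1\le j\le k$, define
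$$D_U=\sum_{i=1}^2\mathbb E\big[\mathbb E[\psi_U\mid y^i]^2\big]+\sum_{\pi\notin U}\big(\mathbb E\,\psi_{U\cup\{\pi\}}\big)^2,$$
with $y$ uniform in $Y_1$.

To bound the first sum, apply item 1 of Lemma 5.1 with $h=1$ to each fiber of $Y_1$ with $y^i$ fixed. Fibers of density below $2^{-q/2}$ have total probability at most $2^{w^3+2-q/2}$, and there are at most $2^{2wj}$ sets $U$. So each $i$ contributes at most $3\lambda^j$ to $\sum_{|U|=j}D_U$. Applying the same item to $Y_1$ for the second sum gives
$$\sum_{|U|=j}D_U\le6\lambda^j+2(j+1)\lambda^{j+1}\le\lambda^{3j}.$$

These numbers control all cells at once:
$$(\mathbb E_{Y_1}1_Z\psi_U)^2\le D_U\quad\text{if $Z$ is $\mathcal Y$, a half cell, or a $\pi$-cell with $\pi\notin U$.}\tag{4}$$
In the first two cases $1_Z$ depends on one half of $y$, and (4) is Cauchy–Schwarz. The indicator of a $\pi$-cell is the average of four signs. Three of them depend on at most one half of $y$, and the fourth is $\pm\psi_{\{\pi\}}$.

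**Step 2: Alice's set.** Let $\mathcal S_j(x)$ be the family of all sets of $j$ positions in rows of $\Gamma$ at which $x$ points. By spreadness, $\sum_{U\in\mathcal S_j(x)}D_U$ has average at most $(4\lambda^3/M)^j$ over $X_0$. Delete every $x$ for which this sum exceeds $(16\lambda^3/M)^j$ for some $j\le k$. By Markov's inequality this removes at most a third of $X_0$. Clean and then flatten the rest to obtain $X_1$.

Let $R$ meet $X_1\times Y_1$ in $X'\times Y'$. The set $X'$ contains at least a $\tau/8$ fraction of $X_0$, except in case (R4) with $Q\notin I$. There it contains at least a $\tau/(8M)$ fraction and lies in $A_Q$. In either case, the spreadness of $X_0$ shows that every subset containing half of $X'$ is $(64/(M\tau),k)$-spread on $\Gamma_R$. Note that $64/(M\tau)\le\rho/2$.

Let $x\in X'$. If $R$ involves a $\pi$-cell, then $x$ does not point at $\pi$, or the row of $\pi$ is not in $\Gamma_R$. So (4) applies to every $U\in\mathcal S_j(x)$ that lies in the rows $\Gamma_R$. Summing over these $U$ gives
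$$\sum_U(\mathbb E_{Y'}\psi_U)^2\le4\tau^{-2}(16\lambda^3/M)^j\le w^{-90j}.\tag{5}$$

If $x$ makes a set $T$ of at most $w$ claims in $\Gamma_R$, expand $1_{B_T}$ in the functions $\psi_U$. By (5) and Cauchy–Schwarz, the fraction of $Y'$ in $B_T$ is at least
$$2^{-|T|}\Big(1-\sum_{j\ge1}w^{-89j/2}\Big)\ge0.9\cdot2^{-|T|}.$$

**Step 3: exceptional points.** Consider the marginals of $e_j^{\Gamma_R}$ on $X'\times Y'$.

The marginal in $y$ is $\sum_U(\mathbb E_{X'}\varphi_U)\psi_U(y)$. By item 2 of Lemma 5.1 its squared coefficients add up to at most $(3\lambda\rho)^j$. The marginal in $x$, once $x^1$ is fixed, is a polynomial in the signs $(-1)^{c_\alpha}$ whose squared coefficients are bounded by (5).

By Lemma 2.2, both marginals have absolute value at most $w^{-j}/2$ outside sets of density $2^{-q}$. Delete these sets for all $R$ and $j$, and call the result $X\times Y$.

This removes at most a $2^{-q/2}$ fraction of each $X'$ and $Y'$. Since $|e_j^{\Gamma_R}|\le2^{w^3}$, the marginals change by less than $w^{-k}/2$, which gives (P2). Properties (P1), (P3) and (P4) held with room to spare before the deletion. For (P4), note that the variance changes by $O(2^{-q/2})$ times the squared oscillation, and the oscillation cannot grow. ∎

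### 5.3 The Error Term

From now on, expectations are over $X\times Y$ unless stated otherwise, and we ignore basic rectangles that miss it. Since $Y\subseteq B_I$, every remaining bad rectangle belongs to a row of $\Gamma$.

We need one elementary estimate. Suppose that a function $G$ on a rectangle has both marginals at least $0.9$, and that $|\mathbb E\,gh(G-1)|\le0.1\|g\|\|h\|$ for all $g(x)$ and $h(y)$. If $\mathbb E\,b=0$, then expanding the square gives
$$\mathbb E\,(a(x)+b(y))^2G\ge0.9(\|a\|^2+\|b\|^2)-0.2\|a\|\|b\|\ge0.8(\|a\|^2+\|b\|^2).\tag{6}$$

The next lemma bounds the error in terms of $F$ itself, however large the coefficients of the proof are.

**Lemma 5.3.** $|\mathbb E\,FK_k^\Gamma|\le\frac1{100}\mathbb E|F|$.

*Proof.* Write $F_R=1_RL_R$ for bad $R$. Move a constant from $b_R$ to $a_R$ so that $b_R$ has mean zero on $Y_R$. Let $\Delta$ be the largest value of $|a_R|$ on $X_R$ or of $|b_R|$ on $Y_R$, over all bad $R$. If there is no bad $R$, or if $\Delta=0$, there is nothing to prove.

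On a bad rectangle $R$ in row $\alpha$ we have $\chi_\alpha=-1$, so (3) gives $K_k^\Gamma=e_k^{\Gamma_R}$ there. The function $F_R$ is a sum of two products $g(x)h(y)$, each bounded by $\Delta$. Item 3 of Lemma 5.1 therefore yields
$$|\mathbb E\,FK_k^\Gamma|\le2^{2w+1}w^{-k}\Delta.\tag{7}$$

It remains to bound $\Delta$. Let $R$ be a bad rectangle attaining it, and let $H=K_w^{\Gamma_R}$. We test $F$ against $F_RH$.

The function attaining $\Delta$ has oscillation at least $\Delta/2$, or it has absolute value at least $\Delta/2$ everywhere. By (P4), in both cases
$$\|a_R\|^2+\|b_R\|^2\ge2^{-8w-2}\Delta^2,$$
with norms taken on $X_R$ and $Y_R$. By (P1), (P2) and Lemma 5.1, inequality (6) applies to $H$ on $X_R\times Y_R$. This rectangle has probability at least $2^{-w}$, so
$$\mathbb E\,F_R^2H\ge2^{-10w}\Delta^2.$$

Let $R'\ne R$ be bad. If it belongs to the same row as $R$, then $F_RF_{R'}=0$. If it belongs to another row $\alpha'$, then $H=e_w^{\Gamma_R\setminus\{\alpha'\}}$ on $R'$ by (3). The function $F_RF_{R'}$ is a sum of four products $g(x)h(y)$, each bounded by $\Delta^2$. So Lemma 5.1 gives $|\mathbb E\,F_RF_{R'}H|\le4w^{-w}\Delta^2$.

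Summing over $R'$, we obtain
$$\mathbb E\,F_RFH\ge\big(2^{-10w}-2^{2w+2}w^{-w}\big)\Delta^2\ge2^{-11w}\Delta^2.$$
On the other hand $|F_R|\le2\Delta$ and $|H|\le2^{w^2+1}$. Hence $\Delta\le2^{2w^2}\mathbb E|F|$. Substituting this into (7) proves the lemma, because $w^{-k}=2^{-w^2\log w}$. ∎

### 5.4 Completing the Proof

*Proof of Lemma 3.4.* Define
$$W=K_k^\Gamma+\tfrac1{100}\,\mathrm{sign}(F).$$
We show that every term on the right of (2) has nonnegative expectation against $W$.

*The error term.* By Lemma 5.3, $\mathbb E\,FW=\mathbb E\,FK_k^\Gamma+\frac1{100}\mathbb E|F|\ge0$.

*Squares.* The rectangle $\mathcal X\times\mathcal Y$ is basic. By (P2) and Lemma 5.1, the marginals of $W$ on $X\times Y$ are within $0.02$ of $1$, and $|\mathbb E\,gh(W-1)|\le0.02\|g\|\|h\|$. Each $h_i$ can be written as $a(x)+b(y)$ with $\mathbb E\,b=0$. So $\mathbb E\,h_i^2W\ge0$ by (6).

*Good rectangles.* Let $R$ be good. If $\Gamma_R=\Gamma$, then by (P2) the marginals of $W$ on $X_R\times Y_R$ are within $0.02$ of $1$. Otherwise $R$ is of type (R4) in a row $\alpha\in\Gamma$, and $\chi_\alpha=1$ on $R$. Then (3) and (P2) show that the marginals are within $0.02$ of $2$.

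In both cases the normalized marginals are probability distributions $\nu$ and $\nu'$. They lie pointwise between $0.9$ and $1.1$ times the uniform distributions on $X_R$ and $Y_R$. By (P1) and (P3), the product $\nu\times\nu'$ is admissible, with $J=I\cup\{Q\}$ in case (R4) and $J=I$ otherwise.

Since $L_R$ is a function of $x$ plus a function of $y$, its expectation against $W$ depends only on the marginals:
$$\mathbb E\,1_RL_RW=(\mathbb E\,1_RW)\cdot\mathbb E_{\nu\times\nu'}L_R\ge0.$$
The inequality is the hypothesis on the premises.

Altogether $\mathbb E\,\ell W\ge0$. By the same identity, $\mathbb E\,\ell W$ is a positive multiple of the expectation of $\ell$ under a product distribution on $X\times Y$. Hence $\ell\ge0$ at some point of $X\times Y$. ∎

## 6 Concluding Remarks

We have shown that dag-like Lovász–Schrijver proofs cannot efficiently establish any superpolynomial circuit lower bound. The argument leaves several questions open.

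**The exponent.** Our $\varepsilon$ is very small, and we have not tried to optimize it. Is the true length $2^{s^{1-o(1)}}$?

**Higher degree.** We do not cover the systems $\mathrm{LS}^d$ of [GHP02], in which nonlinear lines may be multiplied. Their lines no longer split into a function of $x$ plus a function of $y$, and both Section 4 and Section 5 depend on this splitting.

**Monotone circuits.** The planted circuit uses negations. Can $\mathrm{LS}_+$ efficiently prove some superpolynomial lower bound on monotone circuit size?
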